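# Asymptotic Behavior of the Vlasov–Poisson System with Thermal Walls and Large Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Vlasov–Poisson system in a bounded domain whose wall absorbs particles and emits Maxwellian ones. There are no collisions, and the initial datum is any bounded density of finite energy. For an isothermal wall and any smooth domain, we prove that the electric field of every weak solution becomes stationary. In a ball, we prove that every weak solution converges exponentially fast to a unique steady state, with no smallness or symmetry assumption on the data and for any strength of the emission. This persists when the wall temperature varies slightly. For diffuse reflection, we obtain the qualitative statements for bounded solutions. The proofs rest on two rigidity properties: fast particles record the X-ray transform of the time derivative of the potential, and a reflection argument excludes trapped particles in a ball.

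## 1. Introduction

### 1.1. Model

A thermal wall can drive a gas to a steady state even if its particles never collide. For linear equations this mechanism is well understood, and Bernou [6] has established it for arbitrary wall temperatures and degenerate collision rates. We ask whether it survives when the particles interact and the data are far from equilibrium.

Let $\Omega\subset\mathbb R^3$ be bounded, open, connected and smooth, with outward normal $n_x$. Set $G=\Omega\times\mathbb R^3$, $\Sigma=\partial\Omega\times\mathbb R^3$ and $\Sigma_\pm=\{(x,v)\in\Sigma:\pm v\cdot n_x>0\}$. We consider

$$
\begin{cases}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0 &\text{in }\mathbb R_+\times G,\\
E=-\nabla\phi,\quad -\Delta\phi=\rho-b,\quad \rho=\int f\,dv &\text{in }\mathbb R_+\times\Omega,\\
\phi=0\ \text{ on }\partial\Omega,\qquad \gamma_-f=g\ \text{ on }\Sigma_-,\qquad f|_{t=0}=f_0.
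\end{cases}\tag{1.1}
$$

Here $b\in L^\infty(\Omega)$ is a fixed ion background, $\gamma f$ is the trace of $f$, and $\gamma_\pm f$ is its restriction to $\Sigma_\pm$.

### 1.2. Boundary conditions

Fix $\kappa>0$ and let $M(v)=\kappa(2\pi)^{-3/2}e^{-|v|^2/2}$. We use two wall laws.

* **Thermal emission (E).** The wall absorbs all particles that reach it and emits
$$g(x,v)=\varrho(x)\,(2\pi\theta(x))^{-3/2}e^{-|v|^2/(2\theta(x))}.$$
It is *isothermal* if $\varrho\equiv\kappa$ and $\theta\equiv1$, so that $g=M$. We measure the departure from this case by
$$\delta=\|\varrho-\kappa\|_{W^{1,\infty}(\partial\Omega)}+\|\theta-1\|_{W^{1,\infty}(\partial\Omega)}.$$

* **Diffuse reflection (D).** Here $g=j(t,x)M(v)$, where $j$ is determined by $\int\gamma f\,(v\cdot n_x)\,dv=0$.

For $b=0$, the isothermal equilibrium is $f_\infty=Me^{-\phi_\infty}$, where $\phi_\infty$ is the unique solution of
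$$-\Delta\phi_\infty=\kappa e^{-\phi_\infty},\qquad \phi_\infty|_{\partial\Omega}=0.$$
We write $E_\infty$ and $\rho_\infty$ for its field and density.

### 1.3. Assumptions and main results

By a *weak solution* we mean a distributional solution of (1.1) satisfying the following.

**Hypothesis 1.** We have $0\le f\in L^\infty(\mathbb R_+\times G)$, and $t\mapsto\int_G|v|^2f$ is locally bounded on $[0,\infty)$.

In case (E), weak solutions exist for every bounded $f_0\ge0$ of finite kinetic energy, and $\|f\|_\infty\le\max(\|f_0\|_\infty,\|g\|_\infty)$ [1, 3]. A bounded background does not affect these constructions. We assume neither uniqueness nor an energy inequality.

**Theorem 1.** *Consider isothermal emission, with $\Omega$, $b$ and $\kappa$ arbitrary. Every weak solution satisfies, for all $T>0$,*
$$\lim_{t\to\infty}\ \sup_{0\le s\le T}\|E(t+s)-E(t)\|_{L^\infty(\Omega)}=0 .$$
*Moreover, every sequence $t_k\to\infty$ has a subsequence along which $E(t_k)$ converges uniformly to the field $-\nabla\phi_*$ of a steady solution $f_*$. This solution equals $Me^{-\phi_*}$ on almost every orbit issued from the wall.*

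In this generality there may be a continuum of steady states (Section 6). In a ball without background, the dynamics can be described completely.

**Theorem 2.** *Let $\Omega$ be the unit ball, $b=0$, and let $\kappa,A>0$ be arbitrary. There exist $\delta_0,\lambda>0$, depending only on $\kappa$ and $A$, such that the following holds in case (E) whenever $\delta\le\delta_0$. There is a steady solution $\bar f$, with field $\bar E$, such that every weak solution with $\|f\|_\infty\le A$ satisfies*
$$\|f(t)-\bar f\|_{L^1(G)}+\|E(t)-\bar E\|_{L^\infty(\Omega)}\le Ce^{-\lambda t},\qquad t\ge8,$$
*where $C$ depends on the solution. If $\delta=0$, then $\bar f=f_\infty$.*

Since $A$ is arbitrary, *all* weak solutions converge exponentially to $f_\infty$ when the wall is isothermal.

**Theorem 3.** *Consider case (D), with $b=0$ and $\Omega$ star-shaped. Every weak solution of positive mass satisfies the conclusions of Theorem 1, with $f_*=jMe^{-\phi_*}$ on orbits issued from the wall, for a constant $j>0$. If $\Omega$ is a ball, then $E(t)$ converges uniformly, and $f(t)$ weakly, to the field and the distribution of the equilibrium with the same mass.*

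**Remark (The field restores exponential decay).** Without collisions or field, slow particles limit the relaxation to a polynomial rate [2, 5]. The same happens for the linear Boltzmann equation when the collision rate vanishes on an open set [6]. In Theorem 2 the space charge expels these particles.

**Remark (What is not proved).** The constants $\lambda$ and $\delta_0$ come from compactness and are not constructive. We do not treat large temperature variations, nor extend Theorem 2 to all convex domains. Theorem 3 is conditional: in case (D), the known global solutions for large data are only renormalized [19], and we do not know whether they remain bounded. Theorems 1 and 2 are unconditional.

### 1.4. Context, previous results and motivations

The linear theory of relaxation by walls was developed in [2, 5, 6], among other works, and in [13] in the presence of gravity. For nonlinear collisional equations with non-isothermal walls, stability is known near a Maxwellian [8, 15, 17]. The quantitative results for large data, from [7] to the recent [12], are conditional on a priori bounds.

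For the Vlasov–Poisson system, steady states with prescribed inflow were constructed in [22]. The asymptotic stability results we know are perturbative. This is the case for Landau damping [20], and for the results of Kim [14] in a half-space, where a dominant gravity returns the particles to the wall. A condition forcing trajectories to leave the domain plays a similar role in [10]. On the torus no analogue of Theorem 1 can hold, because of traveling BGK waves [16].

The closest earlier work is that of Ben Abdallah and Dolbeault [4]. They introduced the free energy used in Section 3 and showed that large-time limits solve an overdetermined problem, in which the outgoing trace is prescribed as well. As far as we know, without collisions this problem had been analyzed only in one space dimension, under extra regularity assumptions.

### 1.5. Contributions

We prove that, in dimension three, the overdetermined problem forces the field to be static, and we classify its solutions in a ball. We then upgrade the convergence to an exponential one, which is stable under non-isothermal perturbations. To our knowledge, Theorem 2 is the first result in which a nontrivial steady state of the three-dimensional Vlasov–Poisson system attracts large data without symmetry.

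### 1.6. Strategy and plan of the paper

Section 2 collects the linear theory. Section 3 derives uniform bounds from weights that decrease along free flights, in the spirit of [6] and of the moment lemmas of Lions and Perthame.

Section 4 contains the two rigidity arguments. If the outgoing trace is Maxwellian, a particle leaves with the energy it had on entering, so $\partial_t\phi$ integrates to zero along its path. Fast particles move almost along straight lines, and injectivity of the X-ray transform gives $\partial_t\phi=0$. The link between high energies and this transform is familiar in inverse scattering [21]. Next, in a ball, we compare $\phi$ with the potential of a plasma whose core has been emptied. A reflection, as in the moving plane method [9], shows that the outermost trapped particle would be pushed outward.

Section 5 proves Theorem 2. There the linearized problem is treated by the same X-ray argument, and the rate follows by contradiction and compactness, a device also used in [11]. Section 6 gives a counter-example to uniqueness.

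### 1.7. Notations

We set $\langle v\rangle=(1+|v|^2)^{1/2}$, $J=\int vf\,dv$ and $\mathsf D=\partial_t+v\cdot\nabla_x+E\cdot\nabla_v$. Constants $c,C>0$ may change from line to line. Identities involving $f$ hold almost everywhere, and $\rightharpoonup$ denotes weak-$*$ convergence.

## 2. Setting and trace theory

If $0\le f\le A$, then $\rho\le C(\int\langle v\rangle^kf\,dv)^{3/(k+3)}$. By elliptic regularity,
$$\mathcal M_k:=\int_G\langle v\rangle^kf\quad\text{controls}\quad\|E\|_{W^{1,(k+3)/3}(\Omega)}.\tag{2.1}$$
In particular $E\in L^\infty_{\rm loc}(W^{1,5/3})$, and the trace theory of Mischler [18] applies. The function $f$ is continuous in time with values in $L^1_{\rm loc}$, and it has a trace obeying the same pointwise bounds. For $\beta\in C^1$ and $\chi$ Lipschitz with compact support,
$$\Big[\int_G\beta(f)\chi\Big]_{t_0}^{t_1}+\int_{t_0}^{t_1}\!\!\int_\Sigma\beta(\gamma f)\,\chi\,v\cdot n_x=\int_{t_0}^{t_1}\!\!\int_G\beta(f)\,\mathsf D\chi.\tag{2.2}$$

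**Characteristics.** When $E$ is also bounded, (2.2) gives uniqueness of bounded integrable solutions of the linear inflow problem. Hence $f$ is the weak limit of the solutions driven by mollified fields.

If $\rho$ is bounded, then $E$ is log-Lipschitz. After extending $E$ to $\mathbb R^3$, we have a continuous measure-preserving flow. Almost no trajectory is tangent to the wall. Indeed, at bounded speed, a tangent trajectory spends a time $\epsilon$ in a layer where the distance to the wall is $O(\epsilon^2)$ and the normal velocity is $O(\epsilon)$, and this layer has measure $O(\epsilon^3)$. For continuous $g$, passing to the limit in the mollified problems therefore gives
$$f(t,x,v)=g(y,w)\tag{2.3}$$
whenever the backward characteristic from $(t,x,v)$ reaches the wall, with $(y,w)$ its position and velocity at that moment.

If $|E|\le E_0$ and $|v|$ is large in terms of $E_0$, the wall is reached within a time $C/|v|\le1$, and
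$$\big||v|^2-|w|^2\big|\le C.\tag{2.4}$$

**The potential.** Suppose $\rho$ and $J$ are bounded and $\partial_t\rho+\operatorname{div}J=0$. Then $\Delta\partial_t\phi=\operatorname{div}J$, so for every $p<\infty$
$$\phi\in L^\infty_tW^{2,p},\qquad\partial_t\phi\in L^\infty_tW^{1,p}_0,\qquad\frac d{dt}\frac12\int_\Omega|E|^2=-\int_\Omega E\cdot J.\tag{2.5}$$
Thus $E$ is Hölder continuous in $(t,x)$, with bounds depending only on those of $\rho$ and $J$. Also, $\partial_t\phi(t,\cdot)$ is continuous and vanishes on the wall. These facts apply equally to differences of solutions.

## 3. Lyapunov conditions

**Lemma 4.** *Suppose that $f\le A$ and $g\le Ae^{-a|v|^2}$, and that $\int_G|v|^2f\le K$ on $[t-8,t]$. Then $f(t)\le C_0e^{-a|v|^2}$, where $C_0$ depends only on $A,a,K,\Omega,b$.*

*Proof.* Choose $c_1>0$ with $c_1|x|\le\frac12$ on $\Omega$. For $R\ge1$, let
$$m_R=(\langle v\rangle^{-1}+R^{-1})^{-k},\qquad\chi=m_R\Big(1-c_1\frac{x\cdot v}{\langle v\rangle}\Big).$$
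Then $\chi$ is bounded and comparable to $m_R$, and $|\nabla_v\chi|\le Cm_R/\langle v\rangle$. Uniformly in $R$,
$$\mathsf D\chi\le-c_1m_R\langle v\rangle+C(1+|E|)\frac{m_R}{\langle v\rangle}
\le-\frac{c_1}2m_R\langle v\rangle+C(1+|E|)\langle v\rangle^{k-1}\mathbf 1_{\{\langle v\rangle^2\le C(1+|E|)\}}.$$
Since $\langle v\rangle f$ and $|E|f$ are integrable, we may use $\chi$ in (2.2). We discard the outgoing flux, bound $f$ by $A$ in the last term above, and let $R\to\infty$. For $t-8\le s\le s'\le t$ this gives
$$\mathcal M_k(s')+\int_s^{s'}\mathcal M_{k+1}\le C\Big(1+\mathcal M_k(s)+\sup_{[s,t]}\int_\Omega|E|^{(k+4)/2}\Big).$$

The bound on $\mathcal M_2$ controls $E$ in $L^{15/4}$. Taking $k=2$, we find a time in $[t-8,t-7]$ at which $\mathcal M_3\le C$. Taking $k=3$, this bound persists up to time $t$, and by (2.1) it controls $E$ in $L^6$. We can then use $k=3,\dots,8$ successively, losing at most one unit of time for each new moment. Thus $\mathcal M_8\le C$ on $[t-2,t]$, and by (2.1), $|E|\le C$ there.

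For the mollified linear problems on this interval, the claimed bound follows from (2.3)–(2.4) at large velocities and from $f\le A$ elsewhere. It passes to the limit. ∎

Hence, for $t\ge8$, weak solutions have Gaussian decay locally uniformly in time, which justifies the computations below. In case (D) the hypothesis on $g$ holds with $a=\frac12$, because $jM\le\|f\|_\infty$ bounds $j$.

Let $\Psi(y|z)=y\log(y/z)-y+z\ge(\sqrt y-\sqrt z)^2$. Setting $j\equiv1$ for isothermal emission, define
$$H(t)=\int_G\Psi(f|M)+\frac12\int_\Omega|E|^2,\qquad W(t)=\int_{\Sigma_+}\Psi(\gamma f|jM)\,v\cdot n_x.$$

**Lemma 5.** *For isothermal emission, and in case (D), we have $H'=-W$ for $t\ge8$. Consequently $\int_8^\infty W<\infty$, and $f(t)\le C_0e^{-|v|^2/2}$ for all $t\ge8$.*

*Proof.* Apply (2.2) to $f\log f-f$ and to $-f\log M$, and add (2.5). This gives $H'=-\int_\Sigma\Psi(\gamma f|M)\,v\cdot n_x$. In case (D),
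$$\Psi(\gamma f|M)-\Psi(\gamma f|jM)=\gamma f\log j+(1-j)M,$$
and the right-hand side has zero net flux at each point of the wall. In both cases $\Psi(\gamma f|jM)=0$ on $\Sigma_-$, so $H'=-W$.

Young's inequality gives $\frac14|v|^2f\le\Psi(f|M)+Me^{|v|^2/4}$. The kinetic energy is therefore uniformly bounded, and Lemma 4 applies. ∎

When $b=0$, (2.2) and Pohozaev's identity give the virial identity
$$\frac d{dt}\int_Gx\cdot v\,f+\int_\Sigma(x\cdot v)\,\gamma f\,v\cdot n_x=\int_G|v|^2f+\frac12\int_\Omega|E|^2+\frac12\int_{\partial\Omega}(x\cdot n_x)|E|^2.\tag{3.1}$$
It replaces the free energy for non-isothermal walls.

**Lemma 6.** *Let $\Omega$ be the unit ball, $b=0$, $f\le A$ and $g\le Ae^{-a|v|^2}$. There is $C_0=C_0(A,a)$ such that $f(t)\le C_0e^{-a|v|^2}$ for all sufficiently large $t$.*

*Proof.* Set $\mathcal L=\int_G(1+|v|^2-x\cdot v)f+\int_\Omega|E|^2$. The weight is comparable to $\langle v\rangle^2$, so the outgoing flux has a good sign. By (2.2), (2.5) and (3.1),
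$$\mathcal L'\le C-\int_G|v|^2f-\frac12\int_\Omega|E|^2\le C'-c\mathcal L,$$
where we used $\int_Gf\le\int_G|v|^2f+CA$. Thus $\limsup\mathcal L\le C'/c$, and Lemma 4 concludes. ∎

We call *entire* a solution defined for all $t\in\mathbb R$ that satisfies a uniform Gaussian bound.

**Lemma 7.** *Let $f_k\le C_0e^{-a|v|^2}$ be solutions on time intervals exhausting $\mathbb R$. Along a subsequence, $E_k\to E$ locally uniformly on $\mathbb R\times\overline\Omega$, $f_k(t)\rightharpoonup f(t)$ for every $t$, and $\gamma f_k\rightharpoonup\gamma f$. The limit $f$ is an entire solution.*

*Proof.* The fields are equicontinuous by (2.5). The maps $t\mapsto\int_Gf_k(t)\chi$ are equicontinuous by (2.2). It remains to pass to the limit in (2.2) with $\beta(f)=f$. ∎

## 4. Proof of Theorems 1 and 3

### 4.1. Fast particles

**Lemma 8.** *Let $E$, $u$ and $S$ be bounded, with $\mathsf Du=S$ on $\mathbb R\times\Omega\times\{|v|>L_0\}$. Suppose that the trace of $u$, on both $\Sigma_+$ and $\Sigma_-$, is a function $j(t,x)\ge0$ independent of $v$. Set $u_L(t,x,p)=u(t,x,Lp)$, and define $S_L$ in the same way.*

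*(i) The function $j$ depends only on $t$, and $u_L\rightharpoonup j(t)$ as $L\to\infty$.*

*(ii) If $S_L\rightharpoonup S_0(t,x)$, then $S_0=j'$ in the sense of distributions.*

*Proof.* Let $\chi(t,x,p)$ be smooth, with compact support in $t$ and in $p\ne0$. Green's formula with the test function $L^{-3}\chi(t,x,v/L)$ reads
$$L\iint_\Sigma j\chi\,p\cdot n_x=\iint_G\Big[u_L\big(\partial_t\chi+Lp\cdot\nabla_x\chi+L^{-1}E\cdot\nabla_p\chi\big)+S_L\chi\Big],\tag{4.1}$$
where both sides are also integrated in time.

**Step 1.** Divide (4.1) by $L$. Any weak limit $u_0$ of $u_L$ solves $p\cdot\nabla_xu_0=0$ with trace $j$. Hence, on almost every chord of $\Omega$, it equals the value of $j$ at either endpoint. This proves (i) when $j$ is constant.

In general, for almost every $t$, the function $Mu_0(t,\cdot)$ is a non-negative steady solution of free transport with diffuse reflection, bounded by $CM$. In a bounded connected $C^2$ domain, such solutions are multiples of $M$, by the uniqueness statement of [6, Theorem 2] with zero collision kernel. This proves (i).

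**Step 2.** Take $\chi$ with $p\cdot\nabla_x\chi=0$. Since $j=j(t)$, the left-hand side of (4.1) vanishes by the divergence theorem. Letting $L\to\infty$, we get
$$\iint_G(j\,\partial_t\chi+S_0\chi)=0.$$
Choose $\chi=\eta(t)\alpha(p)\exp(i\zeta\cdot\Pi_px)$, where $\Pi_p$ is the orthogonal projection onto $p^\perp$ and $\zeta\in\mathbb R^3$. Let
$$\Theta(x)=\int\big(j\eta'+S_0\eta\big)\,dt.$$
Since $\alpha$ is arbitrary, $\int_\Omega\Theta(x)e^{i\zeta\cdot\Pi_px}dx=0$ for every $p\neq0$. Taking $p\perp\zeta$ shows that the Fourier transform of $\Theta\mathbf 1_\Omega$ vanishes. Thus $\Theta=0$ for every $\eta$, which is (ii). ∎

**Proposition 9.** *Let $f\le C_0e^{-|v|^2/2}$ be an entire solution with $\gamma f=j(t,x)M$ on all of $\Sigma$. Then $j$ is constant. If $j>0$, then $\phi$ is independent of time.*

*Proof.* The function $u=fe^\phi/M$ is bounded and has trace $j$. Since $\mathsf D(\phi+|v|^2/2)=\partial_t\phi$, it solves $\mathsf Du=u\,\partial_t\phi$. Lemma 8 gives $j=j(t)$ and
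$$\int j(t)\big(\eta'(t)+\eta(t)\,\partial_t\phi(t,x)\big)\,dt=0\qquad\text{for all }x\in\Omega,\ \eta\in C_c^\infty(\mathbb R).$$
Let $x$ tend to the wall, where $\partial_t\phi$ vanishes. We obtain $j'=0$, and then $j\,\partial_t\phi=0$. ∎

*Proof of Theorem 1.* Let $t_k\to\infty$. By Lemmas 5 and 7, a subsequence of $f(t_k+\cdot)$ converges to an entire solution $\tilde f$. Since $W$ is integrable and the traces have a Gaussian bound, $\gamma\tilde f=M$ on all of $\Sigma$. By Proposition 9, the potential $\phi_*$ of $\tilde f$ is static. The sequence was arbitrary and the fields converge locally uniformly, so the first assertion follows.

The density of $\tilde f$ is $b-\Delta\phi_*$, which is static too. Any weak limit $f_*$ of $T^{-1}\int_0^T\tilde f\,dt$ is therefore a steady solution with potential $\phi_*$. Its value on orbits issued from the wall follows from (2.3) and the conservation of $|v|^2/2+\phi_*$. ∎

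### 4.2. Absence of trapped particles

**Proposition 10.** *Let $\Omega$ be the unit ball and $b=0$. Let $f$ be an entire solution with $\gamma_-f=M$ and static potential $\phi$. Then almost every backward orbit reaches the wall, and $f=f_\infty$.*

*Proof.* **Step 1: the trapped set.** Let $\mathcal T$ be the set of points whose complete orbit stays in $\overline\Omega$. It is compact, since fast particles leave. The points whose backward orbit never reaches the wall form a set of finite measure, which the backward flow maps into itself while preserving measure. So almost all of them belong to $\mathcal T$. By (2.3), $f=Me^{-\phi}$ outside $\mathcal T$. In particular $\rho>0$.

It suffices to prove that $\mathcal T\subset\{x=0\}$. Suppose otherwise, and let $r_*>0$ be the maximum of $|x|$ on $\mathcal T$, attained at $(x_*,v_*)$. Along the corresponding orbit, $|x|^2$ is maximal at this point. Hence $|v_*|^2+x_*\cdot E(x_*)\le0$, and so
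$$x_*\cdot\nabla\phi(x_*)\ge0.\tag{4.2}$$
If $r_*=1$, this contradicts Hopf's lemma for the superharmonic function $\phi$. Assume $r_*<1$. We know that $\rho=\kappa e^{-\phi}$ for $|x|>r_*$.

**Step 2: emptying the core.** Let $\phi_0$ solve
$$-\Delta\phi_0=\rho_0:=\kappa e^{-\phi_0}\mathbf 1_{\{|x|>r_*\}},\qquad\phi_0|_{\partial\Omega}=0.$$
It is the unique minimizer of a strictly convex functional, hence radial. It is constant on $\{|x|\le r_*\}$ and decreasing outside. Therefore $\nabla\phi_0(x_*)=0$, and $\rho_0$ is a nondecreasing function of $|x|$.

With $N(s)=1-e^{-s}$, the difference $\psi=\phi-\phi_0$ solves
$$-\Delta\psi+\rho_0N(\psi)=\mu:=\rho\,\mathbf 1_{\{|x|\le r_*\}},\qquad\psi|_{\partial\Omega}=0.$$
Since $\mu\ge0$ and $\mu\not\equiv0$, the strong maximum principle gives $\psi>0$ in $\Omega$.

**Step 3: reflection.** Let $\nu=x_*/r_*$ and $U=\{x\in\Omega:x\cdot\nu>r_*\}$. Let $x'$ be the reflection of $x$ in the plane $\{x\cdot\nu=r_*\}$. For $x\in\overline U$,
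$$|x'|^2=|x|^2-4r_*(x\cdot\nu-r_*)\le|x|^2.$$
Thus $\rho_0(x')\le\rho_0(x)$ in $U$, while $\mu=0$ in $U$. As $N(\psi)\ge0$, the function $z(x)=\psi(x')-\psi(x)$ satisfies
$$-\Delta z\ge-\rho_0(x)\big[N(\psi(x'))-N(\psi(x))\big]=-c(x)\,z\quad\text{in }U,$$
with $c\ge0$ bounded. It vanishes on the flat part of $\partial U$ and is positive on the rest.

Hence $z>0$ in $U$, and Hopf's lemma at $x_*$ gives $0<\partial_\nu z(x_*)=-2\partial_\nu\psi(x_*)$. Since $\nabla\phi_0(x_*)=0$, this contradicts (4.2). ∎

*Proof of Theorem 3.* Take the origin as a center of $\Omega$, so that $x\cdot n_x\ge0$. As in the proof of Theorem 1, time translates converge along subsequences to an entire solution $\tilde f$ with trace $jM$ on $\Sigma$. It has the same mass as $f$, and $j$ is constant by Proposition 9.

Suppose $j=0$. Then (3.1) gives $\frac d{dt}\int_Gx\cdot v\,\tilde f\ge\int_G|v|^2\tilde f$. The right-hand side is bounded below by a positive constant, since $\tilde f$ is bounded and has fixed positive mass. This contradicts the Gaussian bound. So $j>0$, and we conclude as for Theorem 1.

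In a ball, Proposition 10 shows that $\tilde f$ is the equilibrium with parameter $j\kappa$. By comparison and Hopf's lemma, its mass $-\int_{\partial\Omega}\partial_n\phi$ is strictly increasing in this parameter. The limit is therefore independent of the subsequence. ∎

## 5. Proof of Theorem 2

From now on $\Omega$ is the unit ball, $b=0$, and we are in case (E). We take $\delta$ small and enlarge $A$ so that $g\le Ae^{-|v|^2/4}$. By Lemma 6, after a translation in time, every solution under consideration satisfies
$$f\le C_0e^{-|v|^2/4}\quad\text{for }t\ge0,\qquad C_0=C_0(A).\tag{5.1}$$

### 5.1. Approach to equilibrium

**Proposition 11.** *For every $\epsilon>0$ there is $\delta_\epsilon>0$ such that, if $\delta\le\delta_\epsilon$, every solution with $f\le A$ satisfies $\limsup_{t\to\infty}\|E(t)-E_\infty\|_\infty\le\epsilon$.*

*Proof.* Otherwise, (5.1) and Lemma 7 produce an entire solution $f$ with inflow $M$ and $E(0)\ne E_\infty$. By Lemma 4 it is bounded by $Ce^{-|v|^2/2}$. Its free energy is bounded and monotone, so $W\in L^1(\mathbb R)$.

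Propositions 9 and 10, applied to limits of translates, show that $E(t)\to E_\infty$ uniformly as $t\to\pm\infty$. Almost every backward orbit of $E_\infty$ reaches the wall transversally. Hence (2.3) gives $f(t)\to f_\infty$ in measure as $t\to\pm\infty$. By dominated convergence, $H$ has the same limit at both ends, and so $W\equiv0$. Propositions 9 and 10 now give $f=f_\infty$, a contradiction. ∎

### 5.2. Characteristics near equilibrium

Write $E_\infty=\mathsf e(r)x/r$ with $r=|x|$, so that $\mathsf e(r)=r^{-2}\int_0^r\rho_\infty(s)s^2ds$. Since $\rho_\infty$ is increasing, the eigenvalues $\mathsf e/r$ and $\mathsf e'=\rho_\infty-2\mathsf e/r$ of $\nabla E_\infty$ are at least
$$\omega^2:=\rho_\infty(0)/3,$$
with equality at the origin. We can therefore fix $r_0\in(0,\frac12)$ and $\epsilon_0>0$ with the following properties.

* Every field that is $\epsilon_0$-close to $E_\infty$ in $L^\infty$ satisfies $x\cdot E\ge c>0$ for $|x|\ge r_0/2$.
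* Every static field $\bar E$ that is $\epsilon_0$-close to $E_\infty$ in $C^1$ satisfies $\xi\cdot\nabla\bar E\,\xi\ge(0.9\,\omega)^2|\xi|^2$ in $\Omega$, and $|\nabla\bar E|\le4\omega^2$ for $|x|\le r_0$.

We call such a static field *admissible* if $\bar E=-\nabla\bar\phi$ with $\bar\phi|_{\partial\Omega}=0$. Its backward characteristic from $(x,v)$ is denoted $(X,V)(s)$, so that $X'=-V$ and $X''=\bar E(X)$. It reaches the wall at a time $\tau(x,v)\le\infty$, and $|V|\le C\langle v\rangle$ by conservation of energy.

Let $\Gamma(x,v)$ be the value of $\log(g/M)$ at $(X,V)(\tau)$. Near a velocity $w$, both $\log(g/M)$ and its Lipschitz constant are $O(\delta\langle w\rangle^2)$.

**Lemma 12.** *The following holds uniformly over admissible fields.*

*(i) $\displaystyle\sup_{x\in\overline\Omega}\int\exp\big(2.6\,\omega\tau(x,v)-|v|^2/16\big)\,dv\le C$.*

*(ii) Let $\tau=\tau(x,v)<\infty$. Let $(\tilde X,\tilde V)$ be a backward characteristic from $(\tilde x,v)$ for a continuous field $\tilde E(s,\cdot)$, $0\le s\le\tau+1$, that is $\epsilon_0$-close to $E_\infty$ in $L^\infty$. Set*
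$$d=e^{2\omega\tau}\Big(|x-\tilde x|+\sup_s\|\tilde E(s)-\bar E\|_\infty\Big).$$
*There is $c_0>0$ such that, if $\langle v\rangle d\le c_0$, then $\tilde X$ reaches the wall at a time $\tilde\tau\le\tau+1$, and the two characteristics remain $Cd$-close up to time $\min(\tau,\tilde\tau)$. With $\tilde\Gamma$ defined as $\Gamma$,*
$$|\tau-\tilde\tau|\le C\sqrt{\langle v\rangle d},\qquad|\Gamma-\tilde\Gamma|\le C\delta\langle v\rangle^4\sqrt d.$$
*If moreover $x=\tilde x$, then $|\tau-\tilde\tau|\le Cd$ and $|\Gamma-\tilde\Gamma|\le C\delta\langle v\rangle^3d$.*

*Proof.* **Step 1: proof of (i).** Consider two characteristics from $x$, with velocities $v_1\neq v_2$, that stay in $\Omega$ up to time $T\ge1$. Their distance $\ell$ satisfies $\ell''\ge(0.9\,\omega)^2\ell$, with $\ell(0)=0$ and $\ell'(0)=|v_1-v_2|$. Since $\ell(T)\le2$, the set $\{v:\tau(x,v)>T\}$ has diameter at most $Ce^{-0.9\,\omega T}$. Its measure is thus at most $Ce^{-2.7\,\omega T}$, and (i) follows.

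**Step 2: separation of trajectories.** Along either characteristic in (ii), the squared radius $q$ satisfies $q''\ge2c$ wherever $q\ge r_0^2/4$. So the set $\{q>r_0^2/4\}$ consists of at most two time intervals, one initial and one final, each of bounded length.

Let $y=2\omega|X-\tilde X|+|V-\tilde V|$. When both positions lie in $\{|x|\le r_0\}$, we have $y'\le2\omega y+\|\tilde E-\bar E\|_\infty$. During the remaining bounded time, the same holds with $C$ in place of $2\omega$. Gronwall's lemma gives $y\le Cd$ up to time $\sigma=\min(\tau,\tilde\tau)$. If $x=\tilde x$, it gives $y(\sigma)\le Cd\min(\sigma,1)$.

**Step 3: exit times.** Let $q_1$ be the squared radius of the characteristic that reaches the wall at time $\sigma$, and $q_2$ that of the other one. Let $[\sigma-l,\sigma]\subset[0,\sigma]$ be the maximal interval on which $q_1\ge\frac14$. Taylor's formula gives
$$q_1'(\sigma)\ge cl+\frac{1-q_1(\sigma-l)}{l}\ge c'\min(\sigma,1),$$
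because either $l=\sigma$ or $q_1(\sigma-l)=\frac14$.

As long as $q_2$ stays above $\frac14$ and the second characteristic stays in $\Omega$,
$$q_2(\sigma+s)\ge1-Cy(\sigma)+\big(c'\min(\sigma,1)-C\langle v\rangle y(\sigma)\big)s+cs^2.$$
For $c_0$ small, the right-hand side stays above $\frac12$. It reaches $1$ within a time $C\sqrt{\langle v\rangle d}$ in general, and within a time $Cd$ if $x=\tilde x$. Finally, the two points of $\Sigma$ that are reached differ by at most $C(d+\langle v\rangle|\tau-\tilde\tau|)$, which gives the bounds on $\Gamma-\tilde\Gamma$. ∎

### 5.3. The steady state

**Proposition 13.** *For small $\delta$ there is a steady solution $\bar f=Me^{-\bar\phi+\Gamma}\le Ce^{-|v|^2/4}$ with $\|\bar\phi-\phi_\infty\|_{C^2}\le C\delta$.*

*Proof.* For an admissible potential $\bar\phi$, conservation of energy shows that $Me^{-\bar\phi+\Gamma}$ is a steady solution of the linear inflow problem. Its density is $\kappa e^{-\bar\phi}+\mathcal R[\bar\phi]$, where
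$$\mathcal R[\bar\phi](x)=e^{-\bar\phi(x)}\int M\,(e^\Gamma-1)\,dv.$$
We estimate differences of $e^\Gamma$ by Lemma 12(ii) when $\langle v\rangle d\le c_0$, and by $|\Gamma|\le C\delta\langle v\rangle^2$ otherwise. Integrating with Lemma 12(i), we obtain
$$\|\mathcal R[\bar\phi]\|_{C^{1/2}}\le C_1\delta,\qquad\|\mathcal R[\bar\phi_1]-\mathcal R[\bar\phi_2]\|_\infty\le C\delta\|\bar\phi_1-\bar\phi_2\|_{C^1}.$$

For $\|R\|_{C^{1/2}}\le C_1\delta$, let $\phi_R$ solve $-\Delta\phi_R=\kappa e^{-\phi_R}+R$ with zero boundary value. The maximum principle and elliptic estimates give
$$\|\phi_R-\phi_\infty\|_{C^2}\le C\delta,\qquad\|\phi_{R_1}-\phi_{R_2}\|_{C^1}\le C\|R_1-R_2\|_\infty.$$
For small $\delta$, the map $R\mapsto\mathcal R[\phi_R]$ therefore sends this ball of $C^{1/2}$ into itself and is a contraction in the uniform norm. The ball is complete for that norm, and the fixed point gives $\bar f$. ∎

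### 5.4. A Liouville theorem for the linearized system

In this subsection $X$, $V$ and $\tau$ refer to $E_\infty$.

**Proposition 14.** *Let $e=-\nabla\psi$ be bounded and continuous on $(-\infty,0]\times\overline\Omega$, with $\psi|_{\partial\Omega}=0$. Suppose that*
$$-\Delta\psi=\int f_\infty h\,dv,\qquad h(t,x,v)=\int_0^{\tau(x,v)}V(s)\cdot e(t-s,X(s))\,ds.\tag{5.2}$$
*Then $e=0$.*

*Proof.* We have $|h|\le C\langle v\rangle\tau$. By Lemma 12(i), the density and current of $f_\infty h$ are bounded.

Let $\mathsf D_\infty$ be the transport operator of $E_\infty$. Then $\mathsf D_\infty h=v\cdot e$ and $\gamma_-h=0$. Since $\int vf_\infty\,dv=0$, the continuity equation holds for $f_\infty h$, so (2.5) applies to $\psi$. Integrating $\mathsf D_\infty h^2=2h\,v\cdot e$ along characteristics and using (2.5), we find
$$Q(t):=\int_Gf_\infty h^2+\int_\Omega|e|^2,\qquad Q'=-\int_{\Sigma_+}f_\infty h^2\,v\cdot n_x.$$
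As $Q$ is bounded, the dissipation is integrable on $(-\infty,0]$.

Let $t_k\to-\infty$. By (2.5), a subsequence of $e(t_k+\cdot)$ converges locally uniformly to some $e_*=-\nabla\psi_*$. The translates of $h$ converge pointwise, including on $\Sigma_+$, to a function $h_*$, and (5.2) holds for the limits on all of $\mathbb R$. By Fatou's lemma, $h_*=0$ on $\Sigma_+$.

The function $u=h_*+\psi_*$ has zero trace and solves $\mathsf D_\infty u=\partial_t\psi_*$. It is bounded at large velocities, where $\tau\le C/|v|$. Lemma 8 gives $\partial_t\psi_*=0$. Then (5.2) gives $h_*=-\psi_*$ and $-\Delta\psi_*+\rho_\infty\psi_*=0$, whence $\psi_*=0$.

Thus $\|e(t)\|_\infty\to0$ as $t\to-\infty$, and $Q(t)\to0$ by dominated convergence. Since $Q$ is non-negative and nonincreasing, $Q\equiv0$. ∎

### 5.5. Conclusion

Let $f$ satisfy (5.1), and set $\mathcal N(t)=\|E(t)-\bar E\|_\infty$. Assume that $\delta$ and $\sup_{t\ge0}\mathcal N$ are small enough for Lemma 12 to apply. Here $\tau$ and $\Gamma$ refer to $\bar E$.

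**Step 1: a pointwise estimate.** Fix $(t,x,v)$ with $\tau\le t-1$. Apply Lemma 12(ii) with $\tilde x=x$ and $\tilde E(s)=E(t-s)$. Along the characteristics of $E$, the forward derivative of $|v|^2/2+\bar\phi$ is $v\cdot(E-\bar E)$. So if $\langle v\rangle d\le c_0$, (2.3) gives
$$\log\frac{f(t,x,v)}{\bar f(x,v)}=\int_0^{\tilde\tau}\tilde V\cdot(E-\bar E)(t-s,\tilde X)\,ds+O(\delta\langle v\rangle^3d).\tag{5.3}$$
The integral is $O(\langle v\rangle d)$. Using the Gaussian bounds, we deduce $|f-\bar f|\le Cd\,e^{-|v|^2/8}$. This inequality also holds when $\langle v\rangle d>c_0$, by the Gaussian bounds alone.

Suppose now that $\mathcal N(s)\le Be^{-\lambda s}$ on $[0,t]$, with $0<\lambda\le\omega/2$. Then $d\le CBe^{-\lambda t}e^{2.5\,\omega\tau}$. For the remaining points we use $\mathbf 1_{\{\tau>t-1\}}\le Ce^{2.5\,\omega(\tau-t)}$. Altogether,
$$|f-\bar f|(t,x,v)\le C\big(Be^{-\lambda t}+e^{-2.5\,\omega t}\big)\exp\big(2.5\,\omega\tau-|v|^2/8\big).\tag{5.4}$$
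By Lemma 12(i), the last factor multiplied by $\langle v\rangle$ is uniformly integrable in $v$, uniformly in $x$ and $\bar E$.

**Step 2: local exponential decay.** We claim that for some large integer $k$, depending only on $\kappa$ and $A$,
$$\delta\le\frac1k\ \text{ and }\ \sup_{t\ge0}\mathcal N(t)\le\frac1k\quad\Longrightarrow\quad\mathcal N(t)<\frac2ke^{-t/k}\ \text{ for all }t\ge0.\tag{5.5}$$
Suppose that (5.5) fails for every large $k$, for some wall data and some solution $f_k$. Let $t_k$ be the first time at which equality holds in its conclusion, and set $\epsilon_k=\frac2ke^{-t_k/k}$. Note that $t_k\ge k\log2$. For $-t_k\le t\le0$, define
$$e_k(t)=\frac{E_k(t_k+t)-\bar E_k}{\epsilon_k},\qquad w_k(t)=\frac{f_k(t_k+t)-\bar f_k}{\epsilon_k}.$$
Then $\|e_k(t)\|_\infty\le e^{|t|/k}$ and $\|e_k(0)\|_\infty=1$.

For large $k$ we have $e^{-1.25\,\omega t_k}\le\epsilon_k$. So (5.4) yields, for $-t_k/2\le t\le0$,
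$$|w_k(t,x,v)|\le Ce^{|t|/k}\exp\big(2.5\,\omega\tau_k(x,v)-|v|^2/8\big).$$
The density and current of $w_k$ are thus bounded, locally uniformly in $t\le0$. By (2.5), along a subsequence $e_k\to e=-\nabla\psi$ locally uniformly on $(-\infty,0]\times\overline\Omega$. The limit satisfies $|e|\le1$ and $\|e(0)\|_\infty=1$.

Both $\bar E_k$ and $E_k(t_k+\cdot)$ converge to $E_\infty$. By Lemma 12(ii), for almost every $(x,v)$ their characteristics and exit times converge to those of $E_\infty$, and $\bar f_k\to f_\infty$. Divide (5.3) by $\epsilon_k$. At a fixed point $(t,x,v)$ we have $d=O(\epsilon_k)$, so the remainder becomes $O(1/k)$.

It follows that $w_k\to f_\infty h$ almost everywhere, with $h$ as in (5.2). Uniform integrability allows us to pass to the limit in Poisson's equation, so $e$ satisfies (5.2). Proposition 14 gives $e=0$, which contradicts $\|e(0)\|_\infty=1$. This proves (5.5).

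**Step 3: end of the proof.** Fix $k$ as in (5.5), with $\lambda:=1/k\le\omega/2$. By Propositions 11 and 13, there is $\delta_0\le1/k$ such that, for $\delta\le\delta_0$, every solution with $f\le A$ satisfies $\limsup_{t\to\infty}\mathcal N(t)<1/k$.

After a translation in time, (5.5) gives $\mathcal N(t)\le Ce^{-\lambda t}$. Then (5.4) and Lemma 12(i) give $\|f(t)-\bar f\|_{L^1}\le Ce^{-\lambda t}$. On the bounded time interval that was discarded, both quantities are bounded for $t\ge8$ by Lemma 4. Finally, $\bar f=f_\infty$ when $\delta=0$, by Proposition 13. ∎

## 6. Counter-example to uniqueness of the limit

Theorem 1 cannot single out one steady state. Let $\Omega$ be arbitrary and let $b>\kappa$ be constant. For $a\ge0$, set
$$\Phi_a(\varepsilon)=\kappa(2\pi)^{-3/2}\times\begin{cases}e^{-\varepsilon},&\varepsilon\ge0,\\1+a(1-e^\varepsilon),&\varepsilon<0,\end{cases}$$
and consider
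$$-\Delta\phi=\int\Phi_a\big(|v|^2/2+\phi\big)\,dv-b,\qquad\phi|_{\partial\Omega}=0.$$
The zero function is a strict supersolution, and the solution of $\Delta\phi=b$ vanishing on the wall is a subsolution. Hence there is a solution $\phi_a\le0$ with $\phi_a\not\equiv0$.

The function $f_a=\Phi_a(|v|^2/2+\phi_a)$ is a bounded steady solution of (1.1) whose trace is $M$. Negative energies occur on an open set, so different values of $a$ give different steady states. They are distinguished by their trapped particles, which Proposition 10 rules out in a ball without background.
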